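\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Cor}{\mathcal C}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\title[Trace functions distinguish conjugacy classes]{Trace functions on $\SL(n,\C)$-character varieties distinguish conjugacy classes for $n\geq 8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

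\begin{document}

\begin{abstract}
We prove that for $n\geq 8$ two elements of a free group, or of a closed orientable surface group, have the same trace function on the $\SL(n,\C)$-character variety only if they are conjugate. For $n=2$ this fails by a theorem of Horowitz, and it was an open question whether it holds for any $n$. For free groups we also determine all coincidences between trace functions for orthogonal and symplectic groups of large rank, and between generalized trace functions for all simple groups of rank at least $8$.

In the last part of the paper, we deduce that free groups and surface groups have a single $8$-dimensional character which separates all their conjugacy classes, that their conjugacy separability growth is polynomial, and that almost every Hitchin representation of dimension $n\geq 8$ has simple length spectrum.
\end{abstract}

\maketitle

\section{Introduction}

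Let $\Gamma$ be a finitely generated group and let $G$ be a connected reductive algebraic group over $\C$. Each $\gamma\in\Gamma$ and each finite dimensional representation $V$ of $G$ give a regular function
$$\tau_{\gamma,V}([\rho])=\tr_V\rho(\gamma)$$
on the character variety $X_G(\Gamma)=\Hom(\Gamma,G)/\!/G$, called a generalized trace function. If $G$ is a classical group and $V$ is its defining representation, we write $\tau_\gamma$ and speak of a trace function.

Sikora studied how much these functions know about $X_G(\Gamma)$. They generate its coordinate ring for $G=\SL(n,\C)$, $\Sp(2n,\C)$ and $\SO(2n+1,\C)$, cf. \cite{S1} and the references there, but in general not for $G=\SO(2n,\C)$, \cite{S2,S3}. In this paper, we ask how much they know about $\Gamma$.

We write $\gamma\sim\delta$ if $\gamma$ and $\delta$ are conjugate, in which case $\tau_\gamma=\tau_\delta$. The converse is false for $G=\SL(2,\C)$ and the free group $F_2=\langle a,b\rangle$. For example, $aba^2b^2$ and $ab^2a^2b$ have the same trace function. Horowitz found arbitrarily large sets of pairwise non-conjugate elements with a common trace function, \cite{Ho}, and Randol concluded that the length spectrum of every closed hyperbolic surface has unbounded multiplicity, \cite{Ra}.

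It is a well known question whether such coincidences exist for $\SL(n,\C)$ with $n\geq 3$, cf. \cite{An,KLSS} and especially the work of Lawton, Louder and McReynolds, \cite{LLM}. Any given pair of conjugacy classes is separated by traces for some $n$ which depends on the pair, cf. \cite{LLM}. To our knowledge, it was not known whether one $n$ can serve for all pairs. We show that it can.

Below, $F_N$ is the free group on $\gamma_1,\dots,\gamma_N$, a positive word is a product of these generators without inverses, and a surface group is the fundamental group of a closed orientable surface of genus at least $2$.

\begin{theorem}[Proof in Sec. \ref{s_main}]\label{main}\
\begin{enumerate}
\item Let $\Gamma$ be $F_N$ or a surface group and let $n\geq 8$. Then $\tau_\gamma=\tau_\delta$ on $X_{\SL(n,\C)}(\Gamma)$ if and only if $\gamma\sim\delta$.
\item For positive words $\gamma,\delta\in F_N$ the same holds for all $n\geq 4$.
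\end{enumerate}
\end{theorem}

The argument also applies to longer linear relations between trace functions, with a bound on $n$ that does not involve the lengths of the words.

\begin{theorem}[Proof in Sec. \ref{s_main}]\label{indep}\
\begin{enumerate}
\item If $\delta_1,\dots,\delta_m\in F_N$ are pairwise non-conjugate, $m\geq 2$ and $n\geq 8(m-1)$, then $\tau_{\delta_1},\dots,\tau_{\delta_m}$ are linearly independent on $X_{\SL(n,\C)}(F_N)$.
\item Let $G=\SO(n,\C)$ with $n\geq 32$ or $G=\Sp(2n,\C)$ with $n\geq 16$. Then $\tau_\gamma=\tau_\delta$ on $X_G(F_N)$ if and only if $\delta\sim\gamma^{\pm1}$.
\end{enumerate}
\end{theorem}

For generalized trace functions the answer can be stated uniformly.

\begin{theorem}[Proof in Sec. \ref{s_gen}]\label{generalized}
Let $G$ be a connected simple algebraic group of rank at least $8$ with Weyl group $W$, and let $\gamma,\delta\in F_N$. Then $\tau_{\gamma,V}=\tau_{\delta,V}$ on $X_G(F_N)$ for all representations $V$ of $G$ if and only if either $\delta\sim\gamma$, or $-1\in W$ and $\delta\sim\gamma^{-1}$.
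\end{theorem}

Thus, for $n\geq 8$, the generalized trace functions of $\SO(2n,\C)$ determine the conjugacy class of $\gamma$ if $n$ is odd, and determine it up to inversion if $n$ is even.

Our first application shows that Randol's theorem has no analogue in high rank.

\begin{corollary}[Proof in Sec. \ref{s_app}]\label{generic}
Let $\Gamma$ be $F_N$ or a surface group and let $n\geq 8$.
\begin{enumerate}
\item For all $\rho$ outside a countable union of proper closed subvarieties of the irreducible variety $\Hom(\Gamma,\SL(n,\C))$, and for all $\gamma\not\sim\delta$, the matrices $\rho(\gamma)$ and $\rho(\delta)$ have different traces and no common eigenvalue.
\item If $\Gamma$ is a surface group, then for almost every Hitchin representation $\rho:\Gamma\to\SL(n,\R)$ the spectral radius of $\rho(\gamma)$ determines the conjugacy class of $\gamma$.
\end{enumerate}
\end{corollary}

Lawton, Louder and McReynolds observed that a character which separates all conjugacy classes would make conjugacy separability polynomially effective, \cite{LLM}. Hence we obtain the following.

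\begin{corollary}[Proof in Sec. \ref{s_app}]\label{separability}
Let $\Gamma$ be $F_N$ or a surface group, with a fixed finite generating set. There are constants $C$ and $d$ such that any two non-conjugate elements of length at most $\ell$ have non-conjugate images in a finite quotient of $\Gamma$ of order at most $C\ell^d$. For $F_N$ one can take $d=63$.
\end{corollary}

The proof of Theorem \ref{main} has two steps. In Sec. \ref{s_corr}, we show that the trace function of a cyclically reduced word on $X_{\SL(2k,\C)}(F_N)$ determines how often each pattern of $k$ letters, placed at prescribed and arbitrarily large distances, occurs in it. These numbers are the correlations of order $k$ of the word. (A related use of $2\times 2$ blocks to isolate terms of top degree appears in \cite{ACDM}, for identities in free group algebras and with matrices of unbounded size.) In Sec. \ref{s_four}, we prove:

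\begin{theorem}[Proof in Sec. \ref{s_four}]\label{four}
Two words of the same length over a finite alphabet which have the same correlations of order $4$ are cyclic shifts of each other.
\end{theorem}

Questions of this kind come from crystallography. Gr\"unbaum and Moore showed that a rational valued function on a finite cyclic group is determined up to translation by its correlations of order at most $6$, \cite{GM}; see \cite{Pe} for other abelian groups. We borrow from them the use of the Fourier transform and of Galois conjugation. Their theorem, used in place of Theorem \ref{four}, would give Theorem \ref{main}(1) for $n\geq 12$. Correlations of order $3$ do not determine a cyclic word, cf. \cite{GM,JK}, so Theorem \ref{four} is sharp.

We do not settle the cases $3\leq n\leq 7$.

\begin{conjecture}
Theorem \ref{main}(1) holds for all $n\geq 3$.
\end{conjecture}

\section{The relation between trace functions and correlations}\label{s_corr}

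Let $A$ be a finite alphabet and let $L\geq 1$. We regard a word $w=w(0)\cdots w(L-1)$ of length $L$ as a map $\Z/L\to A$. A \emph{correlation of order $k$} is a function on such words of the form
$$C_{h,d}(w)=\sum_{i\in\Z/L}h_1(w(i+d_1))\cdots h_k(w(i+d_k)),$$
where $h_1,\dots,h_k:A\to\C$ and $d_1,\dots,d_k\in\Z/L$ are arbitrary. Correlations are invariant under cyclic shifts of $w$. Let $\Cor_k$ be the linear span of the correlations of order $k$.

\begin{lemma}\label{products}
$\Cor_k$ contains the constants, $\Cor_k\subset\Cor_{k+1}$, and $\Cor_k\cdot\Cor_l\subset\Cor_{k+l}$.
\end{lemma}

\begin{proof}
For the first two claims, take some of the $h_j$ equal to $1$. The last one follows from
$$C_{h,d}\cdot C_{h',d'}=\sum_{e\in\Z/L}C_{(h,h'),(d,d'+e)},$$
where $e$ is added to all entries of $d'$.
\end{proof}

We call a family $X=(X_y)_{y\in A}$ of matrices in $\GL(k,\C)$ \emph{admissible} if all $X_y$ have the same determinant. We put $X_w=X_{w(0)}\cdots X_{w(L-1)}$.

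\begin{lemma}\label{positive}
Let $k\geq 2$, let $w_1,\dots,w_m$ be words of length $L$, and let $\alpha_1,\dots,\alpha_m\in\C$. If $\sum_j\alpha_j\tr X_{w_j}=0$ for all admissible families $X$ in $\GL(k,\C)$, then $\sum_j\alpha_jI(w_j)=0$ for all $I\in\Cor_k$.
\end{lemma}

\begin{proof}
Denote the matrix units by $E_{ab}$, with indices taken modulo $k$. Given $h_1,\dots,h_k:A\to\C$, numbers $\ve_1,\dots,\ve_k\in\C$ and $t_1,\dots,t_k\in\C^*$, put
$$X_y=\big(1+\ve_1h_1(y)E_{12}\big)\big(1+\ve_2h_2(y)E_{23}\big)\cdots\big(1+\ve_kh_k(y)E_{k1}\big)\cdot\diag(t_1,\dots,t_k).$$
This family is admissible, since $\det X_y=t_1\cdots t_k$.

Let us compute the coefficient of $\ve_1\cdots\ve_k$ in $\tr X_w$. It is a sum over all ways of choosing each of $E_{12},\dots,E_{k1}$ from exactly one letter of $w$. Suppose that $E_{12}$ is chosen from the letter in position $i$, and rotate the product under the trace so that it begins with that letter. The term vanishes unless $E_{23},\dots,E_{k1}$ follow in this order, that is, unless $E_{j,j+1}$ comes from a position $i+d_j$ with
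\begin{equation}\label{e_order}
0=d_1\leq d_2\leq\dots\leq d_k<L.
\end{equation}
Equalities are allowed here because of the order of the factors in $X_y$. There are $d_{j+1}-d_j$ diagonal factors between $E_{j,j+1}$ and $E_{j+1,j+2}$, and $L-d_k$ of them after $E_{k1}$. Hence the coefficient is
$$\sum_d\ t_2^{d_2-d_1}\cdots t_k^{d_k-d_{k-1}}\,t_1^{L-d_k}\ C_{h,d}(w),$$
summed over all $d$ satisfying (\ref{e_order}).

Different $d$ give different monomials in $t_1,\dots,t_k$. Therefore $\sum_j\alpha_jC_{h,d}(w_j)=0$ for all $h$ and all $d$ as in (\ref{e_order}). Every correlation of order $k$ takes this form after translating all $d_j$ by the same amount and reordering the pairs $(h_j,d_j)$.
\end{proof}

Lemma \ref{positive} treats the letters as independent matrices. To apply it to $F_N$, we degenerate a representation so that each generator and its inverse become independent in the leading order. This doubles the dimension.

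For the rest of this section $A=\{\gamma_1^{\pm1},\dots,\gamma_N^{\pm1}\}$. Recall that the non-trivial conjugacy classes of $F_N$ correspond bijectively to the cyclically reduced words of positive length, up to cyclic shifts. The trivial class is represented by the empty word, of length $0$.

Fix pairwise linearly independent vectors $v_y\in\C^2$, $y\in A$. Let $P_y$ be the projection of $\C^2$ onto $\C v_y$ along $\C v_{y^{-1}}$. Then
$$P_y+P_{y^{-1}}=1\quad\text{and}\quad P_yP_{y^{-1}}=0.$$
For a word $w$ of length $L\geq 1$ put
$$c(w)=\tr\big(P_{w(0)}\cdots P_{w(L-1)}\big).$$
Write $P_y(v)=f_y(v)v_y$. Then $c(w)=\prod_{i\in\Z/L}f_{w(i)}(v_{w(i+1)})$, and $f_y(v_z)=0$ only for $z=y^{-1}$. Consequently, $c(w)\neq0$ whenever $w$ is cyclically reduced.

For an admissible family $X$ in $\GL(k,\C)$ and $s\in\C^*$, define an operator on $\C^k\otimes\C^2$ by
$$\rho_{X,s}(y)=s\,X_y\otimes P_y+s^{-1}\,(X_{y^{-1}})^{-1}\otimes P_{y^{-1}}.$$
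We have
$$\rho_{X,s}(y)\rho_{X,s}(y^{-1})=1\otimes P_y+1\otimes P_{y^{-1}}=1$$
and $\det\rho_{X,s}(y)=\det X_y/\det X_{y^{-1}}=1$. Thus $\rho_{X,s}$ is a representation of $F_N$ in $\SL(2k,\C)$. For a word $w$ of length $L\geq 1$, the trace of $\rho_{X,s}(w)$ is a Laurent polynomial in $s$ of the form
\begin{equation}\label{e_top}
\tr\rho_{X,s}(w)=c(w)\,\tr X_w\cdot s^L+\text{terms of lower degree in }s.
\end{equation}
For $k=1$ and $X_y=1$ the representation takes values in $\SL(2,\C)$, where $\tr g^{-1}=\tr g$. Hence (\ref{e_top}) also shows that
\begin{equation}\label{e_inv}
c(w^{-1})=c(w).
\end{equation}

\begin{proposition}\label{reduction}
Let $k\geq2$ and $L\geq 1$, and let $w_1,\dots,w_m$ be cyclically reduced words of length at most $L$. If $\sum_j\alpha_j\tau_{w_j}=0$ on $X_{\SL(n,\C)}(F_N)$ for some $n\geq 2k$, then
$$\sum_{j:\ w_j\text{ has length }L}\alpha_j\,c(w_j)\,I(w_j)=0\quad\text{for all }I\in\Cor_k.$$
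\end{proposition}

\begin{proof}
Evaluate the relation on the direct sum of $\rho_{X,s}$ and a trivial representation of dimension $n-2k$, and take the coefficient of $s^L$. By (\ref{e_top}), the sum of $\alpha_jc(w_j)\tr X_{w_j}$ over the words of length $L$ vanishes for every admissible $X$. Now apply Lemma \ref{positive}.
\end{proof}

\section{Correlations of order four: proof of Theorem \ref{four}}\label{s_four}

Let $A$ be any finite alphabet and let $w,w':\Z/L\to A$ have the same correlations of order $4$. By Lemma \ref{products}, their correlations of lower order agree as well.

Let $f(i)\in\C^A$ be the standard basis vector indexed by $w(i)$. Fix a primitive $L$-th root of unity $\zeta$ and write
$$f(i)=\sum_{x\in\Z/L}\hat f(x)\,\zeta^{xi},\qquad S=\{x\in\Z/L:\ \hat f(x)\neq0\}.$$
Clearly $0\in S$. Since $f$ is real, $\hat f(-x)=\overline{\hat f(x)}$ and $S=-S$. Define $f'$ and $\hat f'$ from $w'$ in the same way.

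The coordinates of the tensor
$$\sum_if(i+d_1)\otimes\dots\otimes f(i+d_k)=L\sum_{x_1+\dots+x_k=0}\zeta^{x_1d_1+\dots+x_kd_k}\,\hat f(x_1)\otimes\dots\otimes\hat f(x_k)$$
are correlations of $w$ of order $k$. As $d_1,\dots,d_k$ are arbitrary, we conclude that
\begin{equation}\label{e_fourier}
\hat f(x_1)\otimes\dots\otimes\hat f(x_k)=\hat f'(x_1)\otimes\dots\otimes\hat f'(x_k)
\end{equation}
whenever $k\leq4$ and $x_1+\dots+x_k=0$.

For $k=2$ this says that $\hat f'$ has support $S$ and that $\hat f'(x)=\phi(x)\hat f(x)$ for a function $\phi$ from $S$ to the unit circle $U(1)$. The cases $k=1$ and $k=4$ then give $\phi(0)=1$ and
\begin{equation}\label{e_phi}
\phi(x_1)\phi(x_2)\phi(x_3)\phi(x_4)=1\quad\text{for all }x_j\in S\text{ with }x_1+x_2+x_3+x_4=0.
\end{equation}
We need to show that $\phi$ is the restriction of a character of $\Z/L$. To do so, we study all solutions of (\ref{e_phi}) at once.

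Let $B$ be the abelian group with generators $[x]$, $x\in S$, and relations $[0]=0$ and
$$[x_1]+[x_2]+[x_3]+[x_4]=0\quad\text{whenever }x_1+x_2+x_3+x_4=0.$$
Since some $x_j$ may be $0$, the analogous relations with two and three terms hold too. In particular, $[-x]=-[x]$. By (\ref{e_phi}), $\phi$ defines a character of $B$. Let
$$\pi:B\to\Z/L,\quad \pi([x])=x.$$
Our goal is to prove that $\pi$ is injective. Put
$$\tilde S=\{[x]:x\in S\}\quad\text{and}\quad D=\{b-b':\ b,b'\in\tilde S\}.$$
The defining relations of $B$ say that
\begin{equation}\label{e_inj}
\pi\text{ is injective on }D.
\end{equation}

Consider the compact abelian Lie group $H=\Hom(B,U(1))$ and the continuous function
$$\Phi:H\to\C^A,\qquad\Phi(\chi)=\sum_{x\in S}\chi([x])\,\hat f(x).$$
The elements $[x]$ are distinct, as their images under $\pi$ are. Thus $\tilde S$ is exactly the set of elements of $B$ at which the Fourier coefficient of $\Phi$ is non-zero.

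\begin{lemma}\label{finite}\
\begin{enumerate}
\item All coordinates of $\Phi$ take only the values $0$ and $1$.
\item If $\eta\in H$ and $\Phi(\chi\eta)=\Phi(\chi)$ for all $\chi\in H$, then $\eta=1$.
\item $B$ is finite, and $a\tilde S=\tilde S$ for every integer $a$ prime to $|B|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $\chi\in H$ and a letter $y\in A$, and indicate the $y$-th coordinate by a subscript. The function
$$g(i)=\sum_{x\in S}\chi([x])\,\hat f_y(x)\,\zeta^{xi}$$
is real, because $[-x]=-[x]$. For $k=2,3,4$ the relations of $B$ give
$$\sum_ig(i)^k=L\sum_{\substack{x_1,\dots,x_k\in S\\ x_1+\dots+x_k=0}}\chi([x_1]+\dots+[x_k])\prod_{j=1}^k\hat f_y(x_j)=\sum_if_y(i)^k.$$
Therefore
$$\sum_i\big(g(i)^2-g(i)\big)^2=\sum_i\big(f_y(i)^2-f_y(i)\big)^2=0.$$
Hence $\Phi_y(\chi)=g(0)\in\{0,1\}$.

(2) Comparing Fourier coefficients, we see that $\eta$ is trivial on $\tilde S$, which generates $B$.

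(3) By (1) and continuity, $\Phi$ is invariant under translations by the identity component of $H$. That component is trivial by (2), so $H$ and $B$ are finite. The Fourier coefficient of $\Phi$ at $b\in B$ is $|H|^{-1}\sum_\chi\Phi(\chi)\overline{\chi(b)}$. Since $\Phi$ has rational values, the Galois automorphism which raises the $|B|$-th roots of unity to the $a$-th power carries it to the coefficient at $ab$.
\end{proof}

Now fix a prime $p$ and write $B=P\oplus Q$, where $P$ is a $p$-group and $|Q|$ is prime to $p$. We denote the components of $b\in B$ by $b_P$ and $b_Q$, and we put $D_p=D\cap P$.

\begin{lemma}\label{differences}\
\begin{enumerate}
\item $D_p$ is stable under multiplication by integers prime to $p$.
\item For every $b\in\tilde S$, the cyclic group $\langle pb_P\rangle$ is contained in $D_p$.
\item $D_p$ generates $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given an integer $a$ prime to $p$, choose $a'$ prime to $|B|$ with $a'\equiv a$ modulo $|P|$ and $a'\equiv1$ modulo $|Q|$. Then $a'\tilde S=\tilde S$ by Lemma \ref{finite}(3). This proves (1). Taking $a=1+pj$, we get $pjb_P=a'b-b\in D_p$ for all $j\in\Z$, which proves (2).

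Suppose that (3) is false. Then there is $\eta\in H$ of order $p$ which is trivial on $Q$ and on $D_p$. For $q\in Q$, let $\Phi^q$ be the part of the Fourier expansion of $\Phi$ formed by the elements $b\in\tilde S$ with $b_Q=q$. Then $\Phi=\sum_q\Phi^q$ and
$$|Q|\,\Phi^q(\chi)=\sum_{\kappa}\overline{\kappa(q)}\,\Phi(\chi\kappa),$$
where $\kappa$ runs over the characters of $B$ which are trivial on $P$. By Lemma \ref{finite}(1), the coordinates of $|Q|\Phi^q(\chi)$ are algebraic integers.

Any two elements of $\tilde S$ with the same $Q$-component differ by an element of $D_p$, so $\eta$ takes the same value on them. Thus $\Phi^q(\chi\eta)=\omega_q\Phi^q(\chi)$ for a $p$-th root of unity $\omega_q$, and
$$|Q|\,\big(\Phi(\chi\eta)-\Phi(\chi)\big)=\sum_q(\omega_q-1)\,|Q|\,\Phi^q(\chi).$$
In the ring of algebraic integers, each coordinate of the right side is divisible by $1-e^{2\pi\sqrt{-1}/p}$, which is a non-unit dividing $p$. Each coordinate of the left side is $0$ or $\pm|Q|$, and $|Q|$ is prime to $p$. Hence the left side vanishes for all $\chi$. This contradicts Lemma \ref{finite}(2).
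\end{proof}

\begin{lemma}\label{injective}
$\pi$ is injective on $P$.
\end{lemma}

\begin{proof}
Being a subgroup of $\Z/L$, the $p$-group $\pi(P)$ is cyclic. If it is trivial, then $D_p=\{0\}$ by (\ref{e_inj}), and $P=0$ by Lemma \ref{differences}(3).

Assume now that $\pi(P)\neq0$. The elements $b_P$, for $b\in\tilde S$, generate $P$, so we can choose $b\in\tilde S$ such that $\pi(b_P)$ generates $\pi(P)$. By Lemma \ref{differences}(2), $\langle pb_P\rangle$ is a subset of $D_p$, and $\pi$ maps it onto $p\,\pi(P)$.

Let $e\in D_p$. If $\pi(e)$ does not generate $\pi(P)$, then $e\in\langle pb_P\rangle\subset pP$ by (\ref{e_inj}). If $e,e'\in D_p$ both map to generators of $\pi(P)$, then $\pi(e')=\pi(ae)$ for some $a$ prime to $p$, and so $e'=ae$ by Lemma \ref{differences}(1) and (\ref{e_inj}). Since $D_p$ generates $P$, it follows that $P/pP$ is cyclic. Hence $P$ is cyclic. It is generated by $b_P$, because $b_P\notin pP$.

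The kernel of $\pi$ on $P$ is a proper subgroup of $P$, so it lies in $pP=\langle pb_P\rangle\subset D$. By (\ref{e_inj}), it is trivial.
\end{proof}

\noindent{\bf Proof of Theorem \ref{four}:}
Since Lemma \ref{injective} holds for every prime $p$, the map $\pi$ embeds $B$ into $\Z/L$. The character $\phi$ of $B$ therefore extends to $\Z/L$. In other words, there is $j$ such that $\phi(x)=\zeta^{xj}$ for all $x\in S$. Then $f'(i)=f(i+j)$, and so $w'(i)=w(i+j)$, for all $i$.\qed

\section{Proofs of Theorems \ref{main} and \ref{indep}}\label{s_main}

\noindent{\bf Proof of Theorem \ref{indep}(1):}
Suppose that there is a non-trivial linear relation. After discarding the terms with zero coefficients, it reads $\sum_j\alpha_j\tau_{w_j}=0$, where the $w_j$ are at most $m$ cyclically reduced words representing different conjugacy classes, and all $\alpha_j\neq0$. Let $L$ be their maximal length. Then $L\geq1$, since the trace function of the identity is non-zero. Let $w_1,\dots,w_e$ be the words of length $L$.

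No two of these are cyclic shifts of each other. By Theorem \ref{four}, for each $j=2,\dots,e$ there is $I_j\in\Cor_4$ with $I_j(w_1)\neq I_j(w_j)$. Put $k=4(m-1)$. By Lemma \ref{products},
$$I=\prod_{j=2}^e\big(I_j-I_j(w_j)\big)$$
belongs to $\Cor_k$. It vanishes at $w_2,\dots,w_e$ but not at $w_1$. Since $n\geq2k$, Proposition \ref{reduction} gives $\alpha_1c(w_1)I(w_1)=0$, which is a contradiction.\qed
\medskip

For surface groups we use a result of Louder and Touikan, \cite{LT}: if $\Gamma$ is a tower over a free group, then any two non-conjugate elements of $\Gamma$ have non-conjugate images under some homomorphism from $\Gamma$ to a free group. A surface group of genus $g$ is such a tower. Indeed, it is obtained from $F_2=\langle a,b\rangle$ by attaching a surface of genus $g-1$ with one boundary component along $[a,b]$, and it retracts onto $F_2$ so that the image of the attached surface group is non-abelian.
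\medskip

\noindent{\bf Proof of Theorem \ref{main}:}
Only the implication from $\tau_\gamma=\tau_\delta$ to $\gamma\sim\delta$ needs a proof.

(1) For $F_N$ this is the case $m=2$ of Theorem \ref{indep}(1). Let $\Gamma$ be a surface group and let $\gamma\not\sim\delta$. Choose $\psi:\Gamma\to F_N$ with $\psi(\gamma)\not\sim\psi(\delta)$, and then $\rho:F_N\to\SL(n,\C)$ with $\tr\rho\psi(\gamma)\neq\tr\rho\psi(\delta)$. The representation $\rho\psi$ shows that $\tau_\gamma\neq\tau_\delta$.

(2) By restricting to $\SL(4,\C)\subset\SL(n,\C)$, we may assume that $n=4$. Sending all generators to $\diag(t,t^{-1},1,1)$, we see that $\gamma$ and $\delta$ have the same length $L$, and we may assume that $L\geq 1$. Every admissible family in $\GL(4,\C)$, indexed by $A=\{\gamma_1,\dots,\gamma_N\}$, is a common scalar multiple of a family in $\SL(4,\C)$. Hence $\tr X_\gamma=\tr X_\delta$ for all admissible $X$. By Lemma \ref{positive} and Theorem \ref{four}, $\delta$ is a cyclic shift of $\gamma$.\qed
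\medskip

\noindent{\bf Proof of Theorem \ref{indep}(2):}
Since $\tr g^{-1}=\tr g$ in $G$, the condition $\delta\sim\gamma^{\pm1}$ is sufficient. Conversely, suppose that $\tau_\gamma=\tau_\delta$ on $X_G(F_N)$, and represent $\gamma,\delta$ by cyclically reduced words $u,v$. The group $\SL(16,\C)$ embeds into $G$ by the sum of its defining representation, the dual one and a trivial one. Therefore
$$\tau_u+\tau_{u^{-1}}-\tau_v-\tau_{v^{-1}}=0\quad\text{on }X_{\SL(16,\C)}(F_N).$$
We may assume that $u$ has length $L\geq1$ and that $v$ is not longer. Apply Proposition \ref{reduction} with $k=8$. For $I=1$, together with (\ref{e_inv}) and $c(u)\neq0$, it shows that $v$ has length $L$ as well and that $c(u)=c(v)$. Consequently,
\begin{equation}\label{e_sym}
I(u)+I(u^{-1})=I(v)+I(v^{-1})\quad\text{for all }I\in\Cor_8.
\end{equation}
There are finitely many words of length $L$. So, by Theorem \ref{four}, a generic $J\in\Cor_4$ takes different values on any two of them which are not cyclic shifts of each other. Applying (\ref{e_sym}) to $J$ and $J^2$, we find that the unordered pairs $\{J(u),J(u^{-1})\}$ and $\{J(v),J(v^{-1})\}$ coincide. Thus $v$ is a cyclic shift of $u$ or of $u^{-1}$.\qed

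\begin{remark}
By (\ref{e_top}), a non-conjugate pair in $F_N$ with equal trace functions for $\SL(2k,\C)$ yields a non-conjugate pair of positive words in $F_{2N}$ with equal trace functions for $\SL(k,\C)$. Hence an extension of Theorem \ref{main}(2) to $n=3$ would extend Theorem \ref{main}(1) to $n\geq6$.
\end{remark}

\section{Generalized trace functions: proof of Theorem \ref{generalized}}\label{s_gen}

We will use Borel's theorem, \cite{Bo}: if $G$ is connected and semisimple and $1\neq\gamma\in F_N$, then the map $\Hom(F_N,G)\to G$, $\rho\mapsto\rho(\gamma)$, is dominant.

Let $T$ be a maximal torus of $G$. Two elements of $T$ have the same trace in all representations of $G$ if and only if they lie in the same $W$-orbit. Hence $\tr_Vg=\tr_Vg^{-1}$ holds for all $g\in G$ and all $V$ if and only if $-1\in W$. By Borel's theorem it follows that, for $\gamma\neq1$, we have $\tau_{\gamma,V}=\tau_{\gamma^{-1},V}$ for all $V$ if and only if $-1\in W$. It remains to prove that the equalities $\tau_{\gamma,V}=\tau_{\delta,V}$, for all $V$, imply $\delta\sim\gamma^{\pm1}$. By symmetry, we may assume that $\gamma\neq1$.

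Since $G$ has rank at least $8$, its Dynkin diagram has a subdiagram of type $A_7$. Let $\iota:\SL(8,\C)\to G$ be the corresponding homomorphism. It has finite central kernel and maps the diagonal torus $T_8$ into $T$. Put $R=\Hom(F_N,\SL(8,\C))$, and let
$$Y\subset R\times T_8\times T_8$$
be the set of triples $(\rho,a,b)$ such that $a$ and $b$ have the same characteristic polynomials as $\rho(\gamma)$ and $\rho(\delta)$, respectively. The projection $Y\to R$ is finite and surjective, so some irreducible component $Y_0$ of $Y$ maps onto $R$. By Borel's theorem, the coordinate $a$ maps $Y_0$ onto a dense subset of $T_8$.

Our assumption, applied to $\iota\rho$, shows that $\iota(b)\in W\cdot\iota(a)$ at each point of $Y_0$. As $Y_0$ is irreducible, there is a single $w\in W$ such that $\iota(b)=w\cdot\iota(a)$ on $Y_0$. By density, $w$ preserves $\iota(T_8)$. The coroots of $G$ which lie in the Lie algebra of $\iota(T_8)$ are exactly those of the subsystem $A_7$, because that subsystem is given by a subdiagram. Thus $w$ acts on it as an automorphism of $A_7$, that is, as $\pm\sigma$ for a permutation $\sigma\in S_8$.

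Consequently $\iota(b)=\iota(\sigma(a)^{\pm1})$ on $Y_0$, with a fixed sign. Hence $b=\omega\,\sigma(a)^{\pm1}$ for an $8$-th root of unity $\omega$, which is constant on $Y_0$. Taking traces, we get $\tau_\delta=\omega\,\tau_{\gamma^{\pm1}}$ on $X_{\SL(8,\C)}(F_N)$. The trivial representation shows that $\omega=1$, and Theorem \ref{main} gives $\delta\sim\gamma^{\pm1}$.\qed

\section{Generic representations and finite quotients}\label{s_app}

\begin{lemma}\label{irreducible}
Let $n\geq2$ and $1\neq\gamma\in F_N$. The characteristic polynomial of $\rho(\gamma)$ is irreducible over the field of rational functions on $\Hom(F_N,\SL(n,\C))$.
\end{lemma}

\begin{proof}
The ring $\C[\SL(n,\C)^N]$ is integrally closed and its units are constant. A monic factor of degree $j$, with $0<j<n$, would have coefficients in this ring, and its constant term would be a unit. Hence there would be a constant $\kappa$ such that, for every $\rho$, the product of some $j$ eigenvalues of $\rho(\gamma)$ equals $\kappa$. A generic element of $\SL(n,\C)$ does not have this property, so this contradicts Borel's theorem.
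\end{proof}

\noindent{\bf Proof of Corollary \ref{generic}:}
(1) The variety $\Hom(\Gamma,\SL(n,\C))$ is irreducible. This is clear for $F_N$, and it is proved for surface groups in \cite{RBC}. Since $\Gamma$ is countable, it suffices to show for each pair $\gamma\not\sim\delta$ that neither $\tau_\gamma-\tau_\delta$ nor the resultant of the characteristic polynomials of $\rho(\gamma)$ and $\rho(\delta)$ vanishes identically. The first claim is Theorem \ref{main}.

For the second one we may assume, by \cite{LT}, that $\Gamma=F_N$, and by symmetry that $\gamma\neq1$. If the resultant vanished identically, then the two characteristic polynomials would have a common factor. By Lemma \ref{irreducible} they would be equal. This would give $\tau_\gamma=\tau_\delta$, contradicting Theorem \ref{main}.

(2) Let $\mathcal H$ be a connected component of $\Hom(\Gamma,\SL(n,\R))$ consisting of Hitchin representations, cf. \cite{Hi}. These representations are irreducible, and they send all $\gamma\neq1$ to matrices with distinct real eigenvalues, \cite{La}. In particular, they are smooth points of $\Hom(\Gamma,\SL(n,\C))$, cf. \cite{Go}. Therefore $\mathcal H$ is a connected real analytic manifold which is Zariski dense in this variety, and each proper closed subvariety meets $\mathcal H$ in a set of measure zero. So almost every $\rho\in\mathcal H$ has the property in (1).

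If $\rho(\gamma)$ and $\rho(\delta)$ have the same spectral radius for such a $\rho$, then $\rho(\gamma^2)$ and $\rho(\delta^2)$ have a common eigenvalue. Hence $\gamma^2\sim\delta^2$. Since roots in $\Gamma$ are unique, $\gamma\sim\delta$.\qed
\medskip

The deduction of Corollary \ref{separability} follows the idea of \cite{LLM}. We include it for completeness.

\begin{lemma}\label{prime}
For every $c\geq2$ there is $C$ with the following property. If $\ell\geq1$ and $f\in\Z[t_1,\dots,t_e]$ is non-zero, of degree at most $c\ell$, and with coefficients of absolute value at most $c^\ell$, then $f$ takes a non-zero value on $\F_p^{\,e}$ for some prime $p\leq C\ell$.
\end{lemma}

\begin{proof}
By Chebyshev's estimates, for $C$ large enough and all $\ell\geq 1$, the product of the primes in the interval $(c\ell,C\ell]$ exceeds $c^\ell$. One of these primes, $p$, does not divide a chosen non-zero coefficient of $f$. The reduction of $f$ modulo $p$ is a non-zero polynomial of degree less than $p$, so it does not vanish on all of $\F_p^{\,e}$.
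\end{proof}

\noindent{\bf Proof of Corollary \ref{separability}:}
Let $\gamma\not\sim\delta$ have length at most $\ell$. Below, $c$ denotes a constant independent of $\gamma$, $\delta$ and $\ell$.

Suppose first that $\Gamma=F_N$. Define $\rho:F_N\to\SL(8,\Z[t_1,\dots,t_e])$ by sending each generator to a product of elementary matrices $1+t_jE_{ab}$, with a new variable in each factor. Take these products long enough that every representation in $\SL(8,\C)$ is a specialization of $\rho$. By Theorem \ref{main}, the polynomial $\tr\rho(\gamma)-\tr\rho(\delta)$ is non-zero. Its degree is at most $c\ell$ and its coefficients are bounded by $c^\ell$. By Lemma \ref{prime}, $\gamma$ and $\delta$ have different traces under a homomorphism to $\SL(8,\F_p)$ with $p\leq C\ell$. This group has order less than $p^{63}$.

Suppose now that $\Gamma$ is a surface group. Fix $\rho:\Gamma\to\SL(8,\C)$ as in Corollary \ref{generic}(1). Let $\mathcal O\subset\C$ be the ring generated by the matrix entries of the images of the generators and their inverses. Its field of fractions has some finite degree $r$ over a purely transcendental field $\Q(t_1,\dots,t_e)$. The regular representation embeds $\mathcal O$ into the ring of $r\times r$ matrices over $\Z[t_1,\dots,t_e,1/g]$, where $g$ is a common denominator of the entries of the matrices which represent the generators of $\mathcal O$.

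The element $\Delta=\tr\rho(\gamma)-\tr\rho(\delta)$ of $\mathcal O$ is non-zero. The entries of the $r\times r$ matrix $g^{\ell+1}\Delta$ are polynomials divisible by $g$, of degree at most $c\ell$ and with coefficients bounded by $c^\ell$. Applying Lemma \ref{prime} to a non-zero entry, we obtain a ring homomorphism from $\mathcal O$ to the $r\times r$ matrices over $\F_p$, with $p\leq C\ell$, which does not kill $\Delta$. Its image $\bar{\mathcal O}$ is a commutative ring with at most $p^{r^2}$ elements. The images of $\gamma$ and $\delta$ in $\SL(8,\bar{\mathcal O})$ have different traces, and this group has order at most $p^{64r^2}$.\qed

\end{document}
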